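# Strong colorings of $[\omega_n]^{n+1}$ for every $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ for every positive integer $n$. This was previously known for $n\le 3$.

## 1. Introduction

The relation $\kappa\nrightarrow[\omega_1]^r_\theta$ of Erdős, Hajnal and Rado [2] says that some coloring $c:[\kappa]^r\to\theta$ takes every value on $[X]^r$, for every uncountable $X\subseteq\kappa$. Is $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ a theorem of ZFC for every $n$? See [1, 10] for this problem and its history. The best previous results are as follows.

* Todorcevic proved the cases $n=1$ [7] and $n=2$ [8].
* Todorcevic and Zhang [10] recently proved the case $n=3$.
* For general $n$, the relation was known under additional hypotheses, even with $\omega_1$ colors. Shore [6] proved it in $L$, and Todorcevic derived it from square principles (see [10]).

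We settle the problem.

**Theorem (ZFC).** For every $n\ge1$ there is $c_n:[\omega_n]^{n+1}\to\omega$ such that $c_n''[X]^{n+1}=\omega$ for every uncountable $X\subseteq\omega_n$.

The cases $n\geq4$ are new. The parameters are optimal in ZFC. Under GCH, the Erdős–Rado theorem gives $\omega_n\to(\omega_1)^n_\omega$ for all $n\geq 1$, so one can neither lower the dimension nor raise the cardinal. For $n\ge2$, the Chang conjecture $(\omega_n,\omega_1)\twoheadrightarrow(\omega_1,\omega)$ rules out $\omega_1$ colors.

**Method.** The starting point is the pump-up idea of Kojman, Rinot and Steprāns [3, §3]. They read an auxiliary color as an instruction that says where to halt a walk and which enumeration to apply. Our auxiliary color is the splitting pattern of a tuple in a binary tree. It selects the enumerations and supplies a halting time. The halted walk recovers a limit point $\delta$ of $X$, and we read the final color from a ladder on $\delta$. When recovery is impossible, we show that two walks can be made to oscillate.

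We also use Kuratowski's descent through the alephs [4], which Raghavan and Todorcevic [5] applied to higher-dimensional colorings. Oscillation, and the recovery of a limit point from a finite set, are due to Todorcevic [7, 8, 9].

We argue by induction on $n$. The base case $\omega_1\nrightarrow[\omega_1]^2_\omega$ is from [7]. Fix $n\ge2$ and $c_{n-1}$.

## 2. The coloring

The phrase "for $x$ close to $\delta$" means "for all sufficiently large $x<\delta$". For every $\delta<\omega_n$ of cofinality $\omega$, fix a cofinal set $C_\delta\subseteq\delta$ of order type $\omega$.

For sets of ordinals $E,C$, let
$$g(E,C)=|\{E\cap\xi:\xi\in C\}|,\qquad o(E,C)=\varphi(g(E,C)).$$
Here $\varphi(m)$ is the exponent of $2$ in $\lfloor m/2\rfloor$ if $2\le m<\omega$, and is $0$ otherwise. Thus
$$m\equiv2^{k+1}\pmod{2^{k+2}}\quad\Longrightarrow\quad\varphi(m)=\varphi(m+1)=k.\tag{1}$$

### 2.1. Nested closed sets

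We make the following choices once for each $t<\omega_n$, and suppress $t$ from the notation. Put $\bar t=\max(t,\omega_{n-1})$.

An *address* is a sequence $a=(a_1,\dots,a_l)$ with $0\le l\le n$ and $a_i<\omega_{n-i}$. If $l<n$, its *level* is $j(a)=n-1-l$. We write $a\nu$ for $a^\frown\nu$.

Let $A_\emptyset=[0,\bar t]$. Suppose $A_a$ is closed, contains $\bar t$, and has size at most $\aleph_{j(a)}$. Fix a surjection $\omega_{j(a)}\to A_a$ sending $0$ to $\bar t$, and let $A_{a\nu}$ be the closure of the image of $\nu+1$. The sets $A_{a\nu}$ increase with $\nu$, have union $A_a$, and have size less than $\aleph_{j(a)}$. If $j(a)=0$, then $|A_{am}|\le m+1$.

For $x\le\bar t$, let $\pi_a(x)=\min(A_a\setminus x)$. If $a$ has length less than $n$, let
$$e_a(x)=\min\{\nu:\pi_a(x)\in A_{a\nu}\},\qquad a[x]=a^\frown e_a(x).$$
Write $a[x_1,\dots,x_i]$ for $a[x_1]\cdots[x_i]$. The following facts are immediate. In (F2) and (F3), $\delta$ is a limit ordinal.

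* **(F1)** If $A_b\subseteq A_a$, then $\pi_b\circ\pi_a=\pi_b$ and $e_b\circ\pi_a=e_b$.
* **(F2)** If $\delta\notin A_a$, then $\pi_a(x)=\pi_a(\delta)$ for $x$ close to $\delta$.
* **(F3)** If $\delta\in A_a$ and $\nu<e_a(\delta)$, then $e_a(x)>\nu$ for $x$ close to $\delta$.

For a set $H$ of size $j(a)+1$, let $K_a(H)<\omega$ be the largest last coordinate of $a[x_0,\dots,x_{j(a)}]$, over all enumerations $x_0,\dots,x_{j(a)}$ of $H$.

**Lemma 1.** Let $H_0,\dots,H_{j(a)}$ be disjoint subsets of $A_a$, each of size $m+1<\omega$. Some transversal $H$ of these sets has $K_a(H)\ge m$.

*Proof.* If $j(a)=0$, at most $m$ elements of $A_a$ have $e_a$-value below $m$. Otherwise, choose $x\in\bigcup_i H_i$ with $e_a(x)$ maximal. Discard the set containing $x$. The other sets lie in $A_{a[x]}$, so induction applies. ∎

### 2.2. Walks

Fix an address $a$ of level $j$. For $\sigma<\omega_j$, write $x^\sigma=\pi_{a\sigma}(x)$. This is nonincreasing in the *time* $\sigma$, so the *trace*
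$$\operatorname{Tr}_a(x)=\{x^\sigma:\sigma<\omega_j\}$$
is finite. For sequences $w$ of ordinals $\le\bar t$ with $|w|\le j$, define recursively
$$\begin{aligned}
\operatorname{Ad}_\sigma(\emptyset)&=\{a\},\\
h_\sigma(w;x)&=\max\{e_b(x^\sigma):b\in\operatorname{Ad}_\sigma(w)\},\\
\operatorname{Ad}_\sigma(w^\frown x)&=\{b^\frown h_\rho(w;x):\rho\le\sigma,\ b\in\operatorname{Ad}_\rho(w)\}\qquad(|w|<j).
\end{aligned}$$
Put $\operatorname{Ad}(w)=\bigcup_\sigma\operatorname{Ad}_\sigma(w)$ and $R_\sigma(w;x)=\{h_\rho(w;x):\rho\le\sigma\}$. Induction on $|w|$ and (F1) give the following.

* **(W1)** $\operatorname{Ad}(w)$ is a finite set of addresses of level $j-|w|$, and $R_\sigma(w;x)$ is finite.
* **(W2)** For fixed $\sigma$, the objects $\operatorname{Ad}_\sigma(w)$, $h_\sigma(w;x)$ and $R_\sigma(w;x)$ depend only on $x^\sigma$ and the $w_i^\sigma$.
* **(W3)** $h_\sigma(\emptyset;x)\le\sigma$. Hence, if $w\ne\emptyset$ and $b\in\operatorname{Ad}_\sigma(w)$, then $A_b\subseteq A_{a\sigma}$ and $e_b(x^\sigma)=e_b(x)$.
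* **(W4)** $\operatorname{Ad}_\sigma(w)$ and $h_\sigma(w;x)$ are nondecreasing in $\sigma$.

For (W4) with $w=\emptyset$, note that if $\rho<\sigma$ and $x^\sigma\ne x^\rho$, then $x^\sigma\notin A_{a\rho}$.

Define
$$\operatorname{osc}_a(w;x,y)=o\bigl(R_\tau(w;x),R_\tau(w;y)\bigr),\quad\text{where }\tau=e_a(x).$$
For $|w|=j$ and $m<\omega$, define
$$\operatorname{stop}_a(w,m,y)=\min\{\pi_{bm}(y):b\in\operatorname{Ad}(w)\}.$$
The union of the sets $A_{bm}$ occurring here is finite. This gives the recovery property:

* **(W5)** Suppose $|w|=j$, $b\in\operatorname{Ad}(w)$, $\delta\in A_b$ is a limit ordinal, and $m\ge e_b(\delta)$. Then $\operatorname{stop}_a(w,m,y)=\delta$ for $y$ close to $\delta$.

Finally, if $j(a)=0$, put
$$E_a(m,\delta)=C_{\pi_{am}(\delta)}\setminus\max(A_{am}\cap\delta).$$

### 2.3. Definition of $c_n$

Let $\mu$ be the least cardinal with $2^\mu\ge\aleph_n$. Then $|{}^{<\mu}2|\le\aleph_{n-1}$. Fix distinct branches $r_\alpha\in{}^\mu2$ for $\alpha<\omega_n$, and an injection $\#:{}^{<\mu}2\to\omega_{n-1}$.

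The *meet* $\alpha\wedge\beta$ is the longest common initial segment of $r_\alpha$ and $r_\beta$. We write $|p|$ for the length of $p$. The lexicographic order on ordinals is the one induced by their branches.

Consider an $(n+1)$-element set with maximum $t$, and use the objects of §§2.1–2.2 for this $t$. The *pointer* of another element $\alpha$ is $\alpha\wedge t$. A node $p\sqsubset r_t$ is *left* if $r_t(|p|)=1$, and *right* otherwise. Whenever a computation below is undefined, the color is $0$.

**Distinct pointers.** Suppose the $n$ pointers are distinct. List the elements other than $t$ as $\alpha_1,\dots,\alpha_n$, with pointers $p_1\sqsubset\dots\sqsubset p_n$.

* **Rule 0.** If $\alpha_1<\dots<\alpha_n$ and all pointers are on the same side, the color is $c_{n-1}(\{\#p_1,\dots,\#p_n\})$.

Otherwise, let $l\le n$ be maximal such that $p_1,\dots,p_l$ are left.

* **Rule 1** ($l\le n-2$). Put $a=\emptyset[\alpha_1,\dots,\alpha_l]$, $w=(\alpha_{l+1},\dots,\alpha_{n-1})$ and
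$$\delta=\operatorname{stop}_a\bigl(w,K_a(\{\#p_{l+1},\dots,\#p_n\}),\alpha_n\bigr).$$
The color is $o(\operatorname{Tr}_a(\alpha_{l+1}),C_\delta)$.

If $l\ge n-1$, put $a=\emptyset[\alpha_1,\dots,\alpha_{n-1}]$, $\alpha=\alpha_n$ and $m_1=e_a(\#p_n)$.

* **Rule 2** ($l=n-1$). Put $\delta=\pi_{am_1}(\alpha)$ and $m=|C_\delta\cap\min\{\alpha_1,\dots,\alpha_{n-1}\}|$. The color is $o(E_a(m,\delta),C_\delta)$.
* **Rule 3** ($l=n$). Put $\Delta(m)=\max\{|\alpha\wedge z|:z\in A_{am}\}$. Let $m_2>m_1$ be least with $\pi_{am_2}(\alpha)\ne\pi_{am_1}(\alpha)$. Let $m_3>m_2$ be least with $\Delta(m_3)>\Delta(m_2)$. Put $\delta=\pi_{am_3}(\alpha)$. The color is $o(E_a(m_1,\delta),C_\delta)$.

**A shared pointer.** Suppose the pointers are not distinct, and let $q$ be the shortest shared one. Let $\beta_1,\dots,\beta_l$ be the elements with shorter pointers, in order of pointer length. List the elements with pointer $q$ lexicographically as
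$$\beta'_1,\dots,\beta'_f,\ z,\ z',\ w_1,\dots,w_i,$$
where $z,z'$ is the first consecutive pair whose meet has maximal length. Put $x=\min(z,z')$, $y=\max(z,z')$, and
$$a=\begin{cases}\emptyset[\beta_1,\dots,\beta_l,\#q,\beta'_1,\dots,\beta'_f]&\text{if }x=z,\\ \emptyset[\beta_1,\dots,\beta_l]&\text{if }x=z'.\end{cases}$$
Since $l+f+2+i\le n$, we have $i\le j(a)$.

* **Rule 4** ($i<j(a)$). The color is $\operatorname{osc}_a(w;x,y)$.
* **Rule 5** ($i=j(a)$). Put $m=\max\{e_b(x):b\in\operatorname{Ad}(w)\}$ and $\delta=\operatorname{stop}_a(w,m,y)$. The color is $o(\operatorname{Tr}_a(w_1),C_\delta)$, with $x$ in place of $w_1$ if $i=0$.

## 3. Preparing an uncountable set

Fix $X\subseteq\omega_n$ of order type $\omega_1$ and a color $k<\omega$. We must find a member of $[X]^{n+1}$ of color $k$. Let $\gamma=\sup X$.

Suppose first that the meets of distinct elements of $X$ include a strictly increasing chain $\langle s_\xi:\xi<\omega_1\rangle$. Choose $\alpha_\xi\in X$ whose branch extends $s_\xi$ and disagrees with $s_{\xi+1}$ at $|s_\xi|$. Then $\alpha_\xi\wedge\alpha_\eta=s_\xi$ for $\xi<\eta$. Pass to an uncountable set of indices on which $\alpha_\xi$ increases and $r_{\alpha_\xi}(|s_\xi|)$ is constant. Rule 0 applies to all tuples from this set, and the induction hypothesis gives color $k$.

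So we assume from now on that **every chain of meets from $X$ is countable**.

Let $X_s=\{\alpha\in X:s\sqsubset r_\alpha\}$, and call $s$ *heavy* if $X_s$ is uncountable. Fix a large regular $\theta$ and a continuous $\in$-chain $\langle M_\xi:\xi<\omega_1\rangle$ of countable elementary submodels of $H(\theta)$. We require $M_0$ to contain $X$ and the sequences of branches and ladders. Put $\gamma_\xi=\sup(M_\xi\cap\gamma)$. Let $N$ be the set of heavy nodes in $M_0$.

**Lemma 2.** Let $s\in M_0$ be a node, $x\in X_s\setminus M_0$, and $\iota<2$. There is $p\sqsupseteq s$ such that $p^\frown(1-\iota)\sqsubset r_x$ and both $p0$ and $p1$ belong to $N$.

*Proof.* By symmetry, assume $\iota=0$. Call $p\sqsupseteq s$ *good for* $\alpha$ if $p1\sqsubset r_\alpha$ and $p0$ is heavy. Let $W$ be the set of $\alpha\in X_s$ with no good node.

The lexicographic predecessors in $X_s$ of an $\alpha\in W$ lie in sets $X_{p0}$ with $p\sqsupseteq s$ and $p1\sqsubset r_\alpha$. Each of these sets is countable. Only countably many are nonempty, since the corresponding nodes $p$ form a chain of meets.

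So if $W$ were uncountable, it would contain a lexicographically increasing sequence $\langle\alpha_\xi:\xi<\omega_1\rangle$. For each $\xi$, the length of $\alpha_\xi\wedge\alpha_\eta$ is nonincreasing in $\eta>\xi$, hence eventually constant. After thinning, $\alpha_\xi\wedge\alpha_\eta$ is a node $s_\xi$ independent of $\eta>\xi$. Then $s_\xi1\sqsubseteq s_\eta$ for $\xi<\eta$, which is an uncountable chain of meets. Thus $W$ is countable. As $W\in M_0$, we get $x\notin W$.

Now consider the shortest good nodes of the elements of $X_s\setminus W$. They are meets, and they form a chain. Indeed, suppose $p,p'$ are shortest good for $\alpha,\alpha'$, with $u0\sqsubseteq p$ and $u1\sqsubseteq p'$. Then $u$ is a shorter good node for $\alpha'$, a contradiction.

This chain is countable and belongs to $M_0$, so the shortest good node $p$ for $x$ is in $M_0$. Finally, $p1$ is heavy because $X_{p1}\in M_0$ contains $x\notin M_0$. ∎

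For $s\in N$, let $x_s=\min(X_s\setminus\gamma_0)$. Then $x_s\notin M_0$ and $x_s<\gamma_1$. By Lemma 2, every $s\in N$ extends to a *fork*, meaning a node $v$ with $v0,v1\in N$.

Given $s\in N$ and $i<n$, choose forks $u_i,\dots,u_0$ extending $s$, with $u_r0\sqsubseteq u_{r-1}$. Put
$$s^-=u_00,\qquad s^+=u_01,\qquad s_r=u_r1\quad(1\le r\le i).$$
We call this an *$i$-frame above $s$*. Points chosen from $X_{s^-},X_{s^+},X_{s_1},\dots,X_{s_i}$ are lexicographically increasing, and the first two have the unique longest consecutive meet.

"Stationary" will mean stationary in $\gamma$ and consisting of ordinals of cofinality $\omega$. For stationary $S$ and $\varepsilon,\zeta<\gamma$, put
$$S(\varepsilon,\zeta)=\{\delta\in S:\delta>\zeta,\ C_\delta\cap[\varepsilon,\zeta)=\emptyset\}.$$
Call $(S,\varepsilon)$ *free* if $S(\varepsilon,\zeta)$ is stationary for every $\zeta<\gamma$.

**Lemma 3.** Let $S$ be stationary, $\zeta<\gamma$ and $m<\omega$. There is a free pair $(S',\varepsilon)$ with $S'\subseteq S$ and $\varepsilon>\zeta$ such that, for $\delta\in S'$, we have $|C_\delta\cap[\zeta,\varepsilon)|\ge m$ and $|C_\delta\cap\varepsilon|$ is finite and constant.

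*Proof.* A regressive function on a stationary subset of $\gamma$ is bounded on a stationary set. So we may shrink $S$ and find $\varepsilon_0>\zeta$ with $|C_\delta\cap[\zeta,\varepsilon_0)|\ge m$ for all $\delta\in S$.

Some $\varepsilon\ge\varepsilon_0$ makes $(S,\varepsilon)$ free. Otherwise, choose $\varepsilon_0<\varepsilon_1<\cdots$ with every $S(\varepsilon_i,\varepsilon_{i+1})$ nonstationary. Take $\delta\in S$ above $\sup_i\varepsilon_i$ and outside all these sets. Then $C_\delta$ has an infinite subset bounded in $\delta$, which is impossible.

For each $\zeta'>\varepsilon$, some value of $|C_\delta\cap\varepsilon|$ occurs stationarily often in $S(\varepsilon,\zeta')$. One value works for cofinally many $\zeta'$. Let $S'$ consist of the $\delta\in S$ with that value. ∎

Let $D_0=\{\gamma_\xi:\xi<\omega_1\}$, and let
$$D_{r+1}=\{\gamma_\xi\in D_r:\ \sup(S\cap D_r\cap\gamma_\xi)=\gamma_\xi\text{ for every stationary }S\in M_\xi\}.$$
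By continuity and diagonal intersection, each $D_r$ is club in $\gamma$.

**Fix $t\in X$ above some point of $\bigcap_{r<\omega}D_r$.** It will be the maximum of our tuple. For $s\in N$, put $Y_s=X_s\cap[\gamma_0,t)$. This set is cofinal below every $\gamma_\xi\in(\gamma_0,t)$.

For $p\sqsubset r_t$, let $p^*=p^\frown(1-r_t(|p|))$. The elements of $X_{p^*}$ have pointer $p$. By Lemma 2, fix a chain $P$ of nodes on $r_t$, of order type $\omega$, such that $p^*\in N$ for all $p\in P$ and $P$ has infinitely many left and infinitely many right nodes.

## 4. Regions

To avoid keeping track of the index $r$ in $D_r$, we pass to an ultrapower $\mathfrak M$ of $(H(\theta),\in)$ by a nonprincipal ultrafilter on $\omega$. We identify the objects fixed so far with their images. By elementarity, it suffices to find a tuple of color $k$ in $\mathfrak M$.

From now on, ordinals, sets, and words such as "finite" are interpreted in $\mathfrak M$. All the preceding facts hold there. Define the external set
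$$Z=\{\delta<t:\delta\in D_r\text{ for some nonstandard integer }r\}.$$
Notions defined from $Z$ are also external. **Every recursion involving them will have standard finite length, and we never take a minimum or maximum over an external set.** The integers $n$ and $k$ are standard.

By the choice of $t$, the set $Z$ is nonempty. It lies above $\gamma_1$, and its elements have cofinality $\omega$. Since $r-1$ is nonstandard whenever $r$ is, we have:

* **(Z)** If $\gamma_\xi\in Z$ and $S\in M_\xi$ is stationary, then $S\cap Z$ is cofinal below $\gamma_\xi$. In particular, $Z$ is cofinal below each of its points.

A *region* is an open interval $(\varepsilon,\eta)\subseteq(\gamma_1,t)$ that meets $Z$. By (Z), all sufficiently short intervals $(\varepsilon,\delta)$ with $\delta\in Z$ are regions. Hence every region $I$ has the following properties.

* It meets every $Y_s$ with $s\in N$.
* It has subregions $I_0<I_1$.
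* It has a subregion disjoint from any given finite set.
* If $A$ is closed and $Z\cap I\not\subseteq A$, then it has a subregion disjoint from $A$.

A subset of $Z$ is *dense in $I$* if it meets every subregion of $I$. Put $d=2^{k+1}$.

**Lemma 4.** Let $(S,\varepsilon)\in M_0$ be free, and let $I_1<\dots<I_d$ be regions. There are a subregion $I$ of $I_d$ and a set $Z'\subseteq Z\cap S\cap I$, dense in $I$, such that for every $\delta\in Z'$:

1. $C_\delta\setminus\varepsilon$ is contained in $I_1\cup\dots\cup I_d$ and meets each $I_r$;
2. $o(E,C_\delta)=k$ whenever $E$ is disjoint from $\varepsilon\cup I_1\cup\dots\cup I_d$ and has a point between each two consecutive $I_r$.

*Proof.* Choose $\gamma_{\xi_r}\in Z\cap I_r$ for $1\le r\le d$, so that the part $I$ of $I_d$ above $\gamma_{\xi_d}$ is a region. Choose $\zeta_r\in M_{\xi_r}\cap I_r$.

Start with $(S_0,\varepsilon_0)=(S,\varepsilon)$. Lemma 3, applied in $M_{\xi_r}$, gives a free pair $(S_r,\varepsilon_r)\in M_{\xi_r}$ such that $S_r\subseteq S_{r-1}(\varepsilon_{r-1},\zeta_r)$ and $C_\delta$ meets $[\zeta_r,\varepsilon_r)$ for all $\delta\in S_r$. Note that $[\zeta_r,\varepsilon_r)\subseteq I_r$.

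Put $Z'=Z\cap S_d\cap I$. It is dense in $I$ by (Z), and clause 1 holds by construction. For $E$ as in clause 2, $g(E,C_\delta)$ is $d$ or $d+1$, so (1) applies. ∎

## 5. Recovery or oscillation

Fix an address $a$ of level $j$ and a region $J$ with $Z\cap J\subseteq A_a$. In this section all regions are subregions of $J$.

Call a time $\tau<\omega_j$ *thin* if no region $I$ satisfies $Z\cap I\subseteq A_{a\tau}$. The thin times form an initial segment. Call $s\in N$ *thin for $(a,J)$* if $e_a(\beta)$ is thin for every $\beta\in Y_s$. If $j=0$, all times and all nodes in $N$ are thin.

**Throughout this section, assume that $s$ is thin for $(a,J)$.** In particular, thin times exist.

A *box* is a product of at most $j$ regions, possibly the empty product. A region is *$\tau$-clear* if it is disjoint from $A_{a\tau}$, and a box is $\tau$-clear if all its factors are. For thin $\tau$, every region or box can be shrunk to a $\tau$-clear one.

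By (W2), $\operatorname{Ad}_\sigma$, $h_\sigma$ and $R_\sigma$ are constant on $\tau$-clear boxes when $\sigma\le\tau$. We then write $\operatorname{Ad}_\sigma(B)$, $h_\sigma(B;I)$, and so on.

**Lemma 5.** Let $\tau$ be thin and let $I$ be a region. There are a thin $\sigma>\tau$, a point $\eta\in I$, and subregions $I'<\eta<I^+$ of $I$ such that $I'$ is $\sigma$-clear and $e_a(\eta)>\tau$. Moreover, $x^\sigma=\eta$ and $e_a(x)>\tau$ for all $x\in I'$.

*Proof.* Shrink $I$ to be $\tau$-clear. Choose $\delta_0<\beta<\delta_1<\delta_2$ in $I$, with $\delta_i\in Z$ and $\beta\in Y_s$. Then $\pi_a(\beta)\le\delta_1$, so $\pi_a(\beta)\in I$. Hence the thin time $\sigma=e_a(\beta)$ exceeds $\tau$.

Take a $\sigma$-clear subregion $I'$ of $I\cap\beta$, and let $\eta$ be the common value of $x^\sigma$ on $I'$. For $x\in I'$ we have $x\le\pi_a(x)\le\eta\le\delta_1$. So $\pi_a(x)$ and $\eta$ lie in $I$, and hence outside $A_{a\tau}$. Let $I^+$ be the part of $I$ above $\delta_1$. ∎

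**Lemma 6.** There are regions $I_0<I_1$ and a set $Z'\subseteq Z\cap I_1$, dense in $I_1$, such that $o(\operatorname{Tr}_a(x),C_\delta)=k$ for all $x\in I_0$ and $\delta\in Z'$.

*Proof.* Apply Lemma 5 $d$ times, each time to the time $\sigma$ and region $I'$ just obtained. This gives a thin $\sigma$, and regions and points
$$I_0<\eta_d<L_d<\eta_{d-1}<\dots<\eta_1<L_1,$$
such that each $x\in I_0$ has $x^\sigma=\eta_d$ and $\eta_1,\dots,\eta_d\in\operatorname{Tr}_a(x)$.

Shrink each $L_r$ to be $\sigma$-clear. For $x\in I_0$, the trace of $x$ is contained in $A_{a\sigma}\cup[x,\eta_d]$, so it misses every $L_r$. It also lies above $\gamma_0$. Apply Lemma 4 to $L_d,\dots,L_1$ and any free pair in $M_0$. ∎

Fix these $I_0,I_1,Z'$. A box $B$ *catches* $\delta$ if, for some thin $\tau$, the box is $\tau$-clear and $\delta\in A_b$ for some $b\in\operatorname{Ad}_\tau(B)$. For a subregion $U$ of $I_1$, let $\Phi(B,U)$ be the statement:

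> For every subbox $B'\subseteq B$ and subregion $U'\subseteq U$, some subbox of $B'$ catches a point of $Z'\cap U'$.

Both catching and $\Phi$ persist when boxes and regions are shrunk.

**Lemma 7.** Let $B$ be a box of dimension $i<j$, and let $U_0<U_1$ be subregions of $I_1$. Suppose that, for each $\iota<2$, $\Phi(B,U_\iota)$ holds and no subbox of $B\times U_\iota$ catches a point of $Z'\cap U_{1-\iota}$. Then:

**(O$_i$)** For every $s'\in N$ extending $s$, there are $x\in Y_{s'}$, a box $B^*$ of dimension $i$, and a region $I^*>x$ such that $\operatorname{osc}_a(w;x,y)=k$ for all $w\in B^*$ and $y\in I^*$.

*Proof.* **Step 1: markers.** Let $B'$ be a subbox of $B$. A *marker on side $\iota$ over $B'$* is a triple $(\delta,\lambda,V)$, with $\delta\in Z'\cap U_\iota$ and $V$ a finite set of ordinals, such that for some thin $\tau$ the box $B'$ is $\tau$-clear and the following hold.

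(a) For some $b\in\operatorname{Ad}_\tau(B')$, we have $\delta\in A_b$ and $\lambda=e_b(\delta)$.

(b) For each $\nu<\lambda$, for $x$ close to $\delta$, and for all $w\in B'$ and $\sigma\ge\tau$,
$$V\subseteq R_\sigma(w;x)\subseteq V\cup(\nu,\omega_j),$$
and if $x^\sigma\le\delta$ then $h_\sigma(w;x)>\nu$.

A marker remains a marker over any subbox. We claim that if $B'$ catches $\delta\in Z'\cap U_\iota$, then $\delta$ is the first entry of a marker over $B'$.

Suppose $i>0$, and let $\tau$ witness catching. Let $\tau_0\le\tau$ be least such that $\delta\in A_b$ for some $b\in\operatorname{Ad}_{\tau_0}(B')$. Fix such a $b$, and put
$$\lambda=e_b(\delta),\qquad V=\{h_\rho(B';\delta):\rho<\tau_0\}.$$
Only finitely many addresses appear before time $\tau_0$, and their sets omit $\delta$. By (F2) and (W3), for $x$ close to $\delta$ we have $h_\rho(w;x)=h_\rho(w;\delta)$ for all $w\in B'$ and $\rho<\tau_0$. Given $\nu<\lambda$, (F3) yields $h_\rho(w;x)\ge e_b(x)>\nu$ for $x$ close to $\delta$ and all $\rho\ge\tau_0$. This proves (b).

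Suppose $i=0$. Put $\lambda=e_a(\delta)$. It is positive, since otherwise a clear subregion of $U_{1-\iota}$ would catch $\delta$. Put $V=\{e_a(\delta^\rho):\rho<\lambda\}$ and $\tau=\max V<\lambda$. By (F3), some $\beta\in Y_s$ has $e_a(\beta)>\tau$, so $\tau$ is thin. If $\xi=e_a(\delta^\rho)$, then $\delta^\xi=\delta^\rho$. Hence $V=R_\tau(\emptyset;\delta)$.

To verify (b), we may assume $\tau\le\nu<\lambda$. For $x$ close to $\delta$ we have $x^\nu=\delta^\nu>\delta$, so $R_\tau(\emptyset;x)=R_\nu(\emptyset;x)=V$. Any $x^\rho$ below $x^\nu$ is outside $A_{a\nu}$, so its $e_a$-value exceeds $\nu$. This proves (b) and the claim.

**Step 2: comparing two markers.** By $\Phi$ and Step 1, some $B'$ carries markers $(\delta_\iota,\lambda_\iota,V_\iota)$ on both sides. Consider any such pair, with a common witness $\tau$. Then:

(†) If $\sigma\ge\tau$ is thin and $B''\times I\subseteq B'\times U_\iota$ is $\sigma$-clear, then $R_\sigma(B'';I)\subseteq\lambda_{1-\iota}$.

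Indeed, otherwise $h_\sigma(B'';I)\ge\lambda_{1-\iota}$ by (W4). By (a), the box $B''\times I$ would then catch $\delta_{1-\iota}$.

Applying Lemma 5 just below $\delta_\iota$ and then shrinking $B'$ gives:

(‡) For each $\nu<\lambda_\iota$, there are a thin $\sigma>\tau$ and a $\sigma$-clear box $B''\times I\subseteq B'\times U_\iota$ with $h_\sigma(B'';I)>\nu$. Moreover, every $x\in I$ satisfies $e_a(x)>\tau$ and the conclusion of (b) for $\nu$.

By (†), both $\lambda_\iota$ are positive. By (†) and (‡), $V_\iota\subseteq\lambda_{1-\iota}$, and every $\nu<\lambda_\iota$ is below $\lambda_{1-\iota}$. Therefore
$$\lambda_0=\lambda_1=:\lambda,\qquad V_0\cup V_1\subseteq\lambda.$$

**Step 3: extending a marker.** Fix $\iota$ and let $\nu=\max(V_0\cup V_1\cup\{0\})$. Take $\sigma,B'',I$ from (‡), and put $\xi=h_\sigma(B'';I)$. Then $\nu<\xi<\lambda$.

By $\Phi$, some subbox of $B''$ carries a marker $(\delta',\lambda',V')$ with $\delta'\in I$. The marker on the other side persists, so $\lambda'=\lambda$ by Step 2.

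Take $w$ in this subbox, $x\in I$ close to $\delta'$, and a sufficiently large time $\sigma'$. Put $R=R_{\sigma'}(w;x)$. Then $\xi\in R$. Applying (b) to the old and new markers gives
$$R\cap[0,\nu]=V_\iota,\qquad R\cap[0,\xi]=V'\cap[0,\xi].$$
So $V'$ is $V_\iota$ together with a nonempty set above $V_0\cup V_1$.

Doing this on side $0$ and then on side $1$ increases $g(V_0,V_1)$ by exactly one. After fewer than $2^{k+2}$ such rounds, we have markers over some $B'$, with a common witness $\tau$, such that
$$m:=g(V_0,V_1)\equiv2^{k+1}\pmod{2^{k+2}}.$$

**Step 4: choosing the points.** Let $\nu=\max(V_0\cup V_1\cup\{0\})$. Apply (‡) on side $0$, and choose $x\in Y_{s'}\cap I$. The time $\tau^*=e_a(x)$ is thin and exceeds $\tau$.

Shrink $B'$ to a $\tau^*$-clear box $B^*$, and put $R=R_{\tau^*}(B^*;x)$. By (b), $R\cap[0,\nu]=V_0$. Let $\nu'=\max((R\cap\lambda)\cup\{\nu\})<\lambda$.

Choose a $\tau^*$-clear region $I^*\subseteq U_1$ close enough to $\delta_1$ for (b) to hold with $\nu'$. By (b) and (†), $R_{\tau^*}(B^*;I^*)$ is $V_1$ together with a possibly empty subset of $(\nu',\lambda)$. This interval misses $R$. Hence $g(R,R_{\tau^*}(B^*;I^*))$ is $m$ or $m+1$, and (1) finishes the proof. ∎

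**Proposition 8.** If $j\ge1$, then either (O$_i$) holds for some $i<j$, or:

**(R)** There are a box $B$ of dimension $j$, an address $b$ of level $0$, and $\delta\in Z\cap A_b$ such that, for all $w\in B$,
$$b\in\operatorname{Ad}(w)\quad\text{and}\quad o(\operatorname{Tr}_a(w_1),C_\delta)=k.$$

*Proof.* Assume that (O$_i$) fails for all $i<j$. We first show $\Phi(I_0,I_1)$.

Let $U$ be a subregion of $I_1$. Suppose $Z'\cap U$ misses $A_{a\tau}$ for every thin $\tau$. By (W3), no one-dimensional box catches a point of $Z'\cap U$. The zero-dimensional box catches all of these points. Lemma 7 then gives (O$_0$), a contradiction.

So some $\delta\in Z'\cap U$ lies in $A_{a\tau}$ for a thin $\tau$. By Lemma 5, every subregion of $I_0$ has a further subregion $I'$, clear at some thin $\sigma$, with $h_\sigma(\emptyset;I')>\tau$. This $I'$ catches $\delta$. Thus $\Phi(I_0,I_1)$ holds.

Now suppose $\Phi(B,U)$ holds, where $B$ has dimension $i$ with $1\le i<j$ and its first factor lies in $I_0$. We find such a pair in dimension $i+1$. Choose subregions $U_0<U_1$ of $U$. If $\Phi(B\times U_0,U_1)$ holds, we are done. Otherwise, shrink $B,U_0,U_1$ so that no subbox of $B\times U_0$ catches a point of $Z'\cap U_1$. Then $\Phi(B\times U_1,U_0)$ must hold, since otherwise a second shrinking would give the hypotheses of Lemma 7.

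We reach a pair $(B,U)$ with $B$ of dimension $j$. Some subbox of $B$ catches a point $\delta\in Z'$. Its first factor lies in $I_0$, so Lemma 6 gives (R). ∎

## 6. Proof of the theorem

We try to choose $\beta_1,\dots,\beta_{n-1}\in X\cap[\gamma_0,t)$ whose pointers are left, belong to $P$, and strictly increase. At stage $l$, put $a=\emptyset[\beta_1,\dots,\beta_l]$. Let $P_l$ consist of the nodes of $P$ longer than the pointers used so far, and put
$$Q_l=\{x_s:s\in N,\ s\sqsupseteq p0\text{ for some left }p\in P_l\}.$$
We maintain a region $J$ such that:

1. $Z\cap J\subseteq A_a$;
2. $\#p\in A_a$ for all $p\in P_l$;
3. either $Q_l\subseteq A_a$, or $\beta_r<\gamma_1$ for some $r\le l$.

At stage $0$, take $J=(\gamma_1,t)$.

At a stage $l\le n-2$, choose a left $p\in P_l$. If $p0$ is thin for $(a,J)$, stop in **Case A**. Otherwise there are $\beta\in Y_{p0}$ and a subregion $J'\subseteq J$ with $Z\cap J'\subseteq A_{a[\beta]}$. If some $x\in Q_l$ has $e_a(x)>e_a(\beta)$, replace $\beta$ by one such $x$. This preserves the inclusion and makes $\beta<\gamma_1$.

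If now some $q\in P_l$ has $e_a(\#q)>e_a(\beta)$, stop in **Case B**. Otherwise put $\beta_{l+1}=\beta$ and replace $J$ by $J'$. Conditions 1–3 are preserved. If we reach stage $n-1$, we are in **Case C**.

In each case we extend $\{\beta_1,\dots,\beta_l,t\}$ to a tuple of color $k$. To *pad* a set means to bring its size to $n+1$ by adding elements of $X\cap t$ whose pointers are longer than all those already used.

### Case A

Apply Proposition 8 with $s=p0$ and $j=n-1-l\ge1$.

Suppose (O$_i$) holds. Take an $i$-frame above $s$, and obtain $x,B^*,I^*$ using $s'=s^+$. Choose $y\in Y_{s^-}\cap I^*$ and $w\in B^*$ with $w_r\in Y_{s_r}$. Add these points and pad. The shortest shared pointer is $p$, and $x$ is the point called $z'$ in §2.3. So the coloring uses our address $a$, and Rule 4 gives color $k$.

Suppose (R) holds, and put $m=e_b(\delta)$. Choose successive blocks $P^0,\dots,P^j\subseteq P_l$, each of size $m+1$, with $P^0$ consisting of right nodes and the others of left nodes. By condition 2 and Lemma 1, there are $q_r\in P^r$ with
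$$K_a(\{\#q_0,\dots,\#q_j\})\ge m.$$
Choose $w\in B$ with $w_r\in Y_{q_{r-1}^*}$, and then $\alpha\in Y_{q_j^*}$ close to $\delta$. Add these points. The pointers are distinct: first $l$ left ones, then a right one, then $j\ge1$ left ones. So Rule 1 applies. It recovers $\delta$ by (W5), and gives color $k$.

### Case B

Here $Z\cap J'\subseteq A_{a[\#q]}$. Reset $(a,J)$ to $(a[\#q],J')$, and put $u=q^*$. Repeat the following step.

Choose a fork $v\sqsupseteq u$. If $v0$ is thin for $(a,J)$, put $s=v0$ and stop. Otherwise choose $\beta'\in Y_{v0}$ and a subregion $J''\subseteq J$ with $Z\cap J''\subseteq A_{a[\beta']}$. Replace $(a,J,u)$ by $(a[\beta'],J'',v1)$.

This stops at level $0$ at the latest. We obtain points $\beta'_1,\dots,\beta'_f$, which we add to the tuple, and a node $s$ thin for $(a,J)$, where
$$a=\emptyset[\beta_1,\dots,\beta_l,\#q,\beta'_1,\dots,\beta'_f],\qquad j=j(a)=n-2-l-f.$$

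For a suitable $i\le j$, we take an $i$-frame above $s$, add points $x\in Y_{s^-}$, $y\in Y_{s^+}$ and $w_r\in Y_{s_r}$ with $x<y$, and pad. For any such choice, $q$ is the shortest shared pointer. The elements with pointer $q$ have the lexicographic listing
$$\beta'_1,\dots,\beta'_f,x,y,w_1,\dots,w_i,$$
and $x\wedge y$ is the longest consecutive meet. So the coloring uses our $a,w,x,y$. There are three possibilities.

* **$j\ge1$ and (O$_i$) holds.** Use $s'=s^-$ to obtain $x,B^*,I^*$, and choose $w\in B^*$ and $y\in I^*$. Rule 4 gives color $k$.
* **$j\ge1$ and (R) holds.** Take $i=j$ and $w\in B$. By (F3), choose $x<\delta$ with $e_b(x)\ge e_b(\delta)$. Then choose $y>x$ close to $\delta$. By (W5), Rule 5 recovers $\delta$ and gives color $k$.
* **$j=0$.** Take $i=0$. Use Lemma 6 and fix $\delta\in Z'$. All times are thin, so Lemma 5 lets us choose $x\in I_0\cap Y_{s^-}$ with $e_a(x)>e_a(\delta)$. Choose $y$ close to $\delta$. Again Rule 5 recovers $\delta$ and gives color $k$.

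### Case C

Now $j(a)=0$. Write $F_m=A_{am}$, a finite set. Shrink $J$ so that it contains no $\beta_r$, and fix $\delta^-<\delta^+$ in $Z\cap J$. By condition 2, $e_a(\#p)$ is unbounded both on the left nodes and on the right nodes of $P_{n-1}$.

**Claim.** Let $(S,\varepsilon)\in M_0$ be free. Suppose $m\le m'$ and $\delta^-,\delta^+\in F_m$. There is $\delta\in Z\cap S\cap(\delta^-,\delta^+)$ such that
$$F_{m'}\cap[\delta,\delta^+)=\emptyset,\qquad C_\delta\cap[\varepsilon,\delta^-)=\emptyset,\qquad o(E_a(m,\delta),C_\delta)=k.$$

*Proof.* The proper initial segments of $C_{\delta^+}$ are finite. So we can choose $d$ increasing regions inside $(\max(F_{m'}\cap\delta^+),\delta^+)$ that miss $C_{\delta^+}$ and are separated by its points. For $\delta$ in any of them,
$$E_a(m,\delta)=C_{\delta^+}\setminus\max(F_m\cap\delta^+).$$
This set has no elements below $\delta^-$, and $\varepsilon<\delta^-$. Apply Lemma 4. ∎

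**Subcase C1: some $\beta_r$ is below $J$.** By Lemma 3, choose a free pair $(S,\varepsilon)\in M_0$ on which $|C_\delta\cap\varepsilon|$ has a constant value $m\ge e_a(\delta^-),e_a(\delta^+)$. Take $\delta$ from the Claim with $m'=m$. Since $\varepsilon<\gamma_0\le\min_r\beta_r<\delta^-$, we have
$$|C_\delta\cap\min_r\beta_r|=m.$$
Choose a right $p\in P_{n-1}$ with $e_a(\#p)\ge e_a(\delta)$, and add a point $\alpha\in Y_{p^*}$ close to $\delta$. Both sides occur among the pointers, so Rule 2 applies. It recovers $\delta$ and $m$, and gives color $k$.

**Subcase C2: every $\beta_r$ is above $J$.** By condition 3, $Q_{n-1}\subseteq A_a$. Choose a left $p\in P_{n-1}$ with
$$m_1:=e_a(\#p)\ge e_a(\delta^-),e_a(\delta^+).$$
Put $x=x_{p0}$, which lies in $A_a$. Take $\delta$ from the Claim, using any free pair in $M_0$, with $m=m_1$ and $m'=\max(m_1,e_a(x))$.

Let $m_2$ be least such that $F_{m_2}$ meets $[\delta,\delta^+)$. Then $m'<m_2\le e_a(\delta)$. In particular, $x\in F_{m_2}$.

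By Lemma 2, there are infinitely many forks $v$ with $p0\sqsubseteq v\sqsubset r_x$. The corresponding nodes $s=v^\frown(1-r_x(|v|))$ are pairwise incomparable. Choose $v$ and $s$ so that no $z\in F_{e_a(\delta)}$ has $s\sqsubset r_z$.

Let $m_3$ be least such that some $z\in F_{m_3}$ has $s\sqsubset r_z$. It exists because $x_s\in Q_{n-1}\subseteq A_a$, and $m_3>e_a(\delta)$. Add a point $\alpha\in Y_s\cap\delta$ with $F_{m_3}\cap[\alpha,\delta)=\emptyset$.

All pointers are left, and $\alpha$ has the longest one, $p$. Since $\alpha<\beta_1$, Rule 0 does not apply, so Rule 3 does. We check that it computes our $m_2$ and $m_3$.

For $m\le m_3$ we have $\pi_{am}(\alpha)=\pi_{am}(\delta)$. This equals $\delta^+$ for $m_1\le m<m_2$, and changes at $m_2$. For $m_2\le m<m_3$, the set $F_m$ contains $x$ but no point whose branch extends $s$, so $\Delta(m)=|v|$. On the other hand, $\Delta(m_3)>|v|$. Thus Rule 3 recovers $\pi_{am_3}(\alpha)=\delta$, and gives color $k$.

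In every case, $\mathfrak M$ satisfies that some member of $[X]^{n+1}$ has color $k$. By elementarity, the same holds in $V$. Since $X$ and $k$ were arbitrary, $c_n$ witnesses $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$. ∎
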